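\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\db}{\bar\partial}
\newcommand{\hT}{\widehat T}
\newcommand{\hX}{\widehat X}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The conformal spectrum of the equilateral torus}
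\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in the conformal class of the equilateral torus, the supremum of the $k$th Laplace eigenvalue times the area is $8\pi^2/\sqrt3+8\pi(k-1)$ for every $k\geq1$. We compute the same suprema for all the conformal classes in a neighborhood which does not depend on $k$, and this proves the conjecture of Kao, Lai and Osting in that neighborhood. The main step is a control of the energy of harmonic tori in spheres by their spectral index. It is obtained by intersecting one half of their Fermi curve with curves defined by Eisenstein series. We also deduce optimal conformal bounds for the Finsler--Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

Let $c$ be a conformal class of Riemannian metrics on a closed surface, and write $0=\lambda_0(g)<\lambda_1(g)\leq\lambda_2(g)\leq\dots$ for the Laplace spectrum of a metric $g$. Korevaar \cite{Kor} proved that the numbers
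\[
 \Lambda_k(c):=\sup_{g\in c}\ \lambda_k(g)\vol(g)
\]
are finite and grow at most linearly in $k$. Colbois and El Soufi \cite{CES} named them the \emph{conformal spectrum} of $c$. Korevaar's bound is a coarse one, which is what allowed Barthelm\'e and Colbois \cite{BC} to carry it over to Finsler metrics by a bi-Lipschitz comparison. In this article we are interested in the exact values.

To our knowledge, the whole conformal spectrum has been computed in two cases only. On the sphere, $\Lambda_k=8\pi k$ by a theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1}. On the projective plane, $\Lambda_k=4\pi(2k+1)$ by a theorem of Karpukhin \cite{Kar}. Both proofs rest on the twistor description of harmonic maps from $\Sph^2$ to spheres, which forces their energy to be quantized. Neither this description nor the quantization holds for general harmonic tori.

On the torus, Nadirashvili \cite{Nad} showed that $\lambda_1\vol\leq8\pi^2/\sqrt3$, with equality for the flat equilateral metric. On the basis of numerical experiments, Kao, Lai and Osting \cite{KLO} conjectured that, for any metric on the torus and any $k\geq1$,
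\begin{equation}\label{eq_KLO}
 \lambda_k(g)\vol(g)\leq\frac{8\pi^2}{\sqrt3}+8\pi(k-1).
\end{equation}
The right-hand side is approached by an equilateral torus with $k-1$ round spheres attached. The case $k=2$ is the subject of recent preprints of Pigazzini \cite{Pig}, who obtains \eqref{eq_KLO} in that case by a folding argument, and of Kang \cite{Kang}. For $k\geq3$, we know of no conformal class on the torus for which $\Lambda_k$ has been determined.

Recall that a conformal class on the torus is represented by $\CC/(\Z+\tau\Z)$, with $\im\tau>0$, $|\tau|\geq1$ and $|\re\tau|\leq1/2$. We call it $c_\tau$. The equilateral class corresponds to $\tau=e^{i\pi/3}$. Our main result is the following.

\begin{thmintro}\label{thmintro_spectrum}
There exists a neighborhood $\mathcal U$ of the equilateral class in the moduli space of tori such that, for any $c_\tau\in\mathcal U$ and any $k\geq1$,
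\[
 \Lambda_k(c_\tau)=\frac{4\pi^2}{\im\tau}+8\pi(k-1).
\]
For $k\geq2$, no smooth metric attains this supremum. In particular, the conformal spectrum of the equilateral torus is
\[
 \Lambda_k=\frac{8\pi^2}{\sqrt3}+8\pi(k-1).
\]
\end{thmintro}

So \eqref{eq_KLO} holds, for all $k$ at once, for every metric whose conformal class is in $\mathcal U$, and the equilateral class is a strict local maximum of every $\Lambda_k$. There is no restriction on the conformal factor. On the other hand, $\mathcal U$ comes from a compactness argument and is not explicit, and we do not prove \eqref{eq_KLO} outside of it.

By the existence theory of Nadirashvili--Sire \cite{NS} and Petrides \cite{Pet}, Theorem \ref{thmintro_spectrum} reduces to a statement about harmonic maps. The \emph{index} of a harmonic map $\Phi$ to a unit sphere will always mean the number of negative eigenvalues of $-\Delta-|d\Phi|^2$ acting on functions.

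\begin{thmintro}\label{thmintro_energy}
There exists a neighborhood $\mathcal U$ of the equilateral class with the following property. If the conformal class of a torus $T$ is in $\mathcal U$ and $\Phi\colon T\to\Sph^n$ is a harmonic map of index $k\geq2$, with $n$ arbitrary, then
\[
 \int_T|d\Phi|^2<8\pi k+\frac{13\pi}{2}.
\]
\end{thmintro}

The point of the constant is that $13\pi/2<8\pi^2/\sqrt3-8\pi$.

To prove Theorem \ref{thmintro_energy}, we look at the solutions of $\Delta\psi+|d\Phi|^2\psi=0$ on the plane which are periodic up to a character. These characters form a complex curve, the Fermi curve. When $\Phi$ is harmonic, this curve has a distinguished half, spread over the dual torus, and the energy of $\Phi$ is $4\pi$ times its mean number of sheets. This is our substitute for the quantization of the energy. The index controls the sheets above one point, the trivial character. We propagate this information by counting intersections with a pencil of curves built from Eisenstein series, and conclude with a reverse isoperimetric inequality and Suita's inequality.

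Several ingredients have a history. Spectral curves of harmonic tori, and the expression of the energy as a residue on them, go back to Hitchin \cite{Hit}. Fermi curves are studied in \cite{Kri}, and Krichever and Nekrasov \cite{KN} related them to harmonic maps into spheres. The operator $H$ of Section \ref{sec_fermi} is a version of the recursion operator of Pinkall and Sterling \cite{PS}. The curves of our pencil are tangential covers in the sense of Treibich and Verdier \cite{TV}, and locating their real points is a problem of the same kind as the one solved by Lin and Wang \cite{LW} for the Green function of a torus. We prove directly what we need from these theories.

Finally, Theorem \ref{thmintro_spectrum} gives an optimal form of the conformal bound of \cite{BC} on some Finsler tori. For a Finsler metric $F$, let $g_F$ be the Riemannian metric dual to the symbol of the Finsler--Laplacian of \cite{Bar}, and let $a_F$ be the density of the Holmes--Thompson volume with respect to the volume of $g_F$.

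\begin{thmintro}\label{thmintro_finsler}
Let $F$ be a Finsler metric on the torus such that the conformal class $c_\tau$ of $g_F$ is in the neighborhood $\mathcal U$ of Theorem \ref{thmintro_spectrum}. For any $F'$ conformal to $F$ and any $k\geq1$,
\[
 \lambda_k(F')\vol(F')\leq(\max a_F)\left(\frac{4\pi^2}{\im\tau}+8\pi(k-1)\right).
\]
If $a_F$ is constant, for instance if $F$ is invariant by translations, this bound is optimal for every $k$.
\end{thmintro}

\subsection*{Structure of this paper}
Section \ref{sec_definitions} fixes the notation and states the known results on maximal metrics. In Section \ref{sec_fermi}, we construct the half of the Fermi curve and establish its properties (Theorem \ref{thm_half}). In Section \ref{sec_sheets}, we bound its number of sheets above certain points of the dual torus, that we call good. These two sections are valid for any torus.

In Section \ref{sec_equilateral}, we find enough good points on the equilateral torus to prove Theorem \ref{thmintro_energy}. Theorems \ref{thmintro_spectrum} and \ref{thmintro_finsler} are deduced in Section \ref{sec_applications}.

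\section{Definitions}\label{sec_definitions}

\subsection{Energy and index}

Let $T=\CC/\Gamma$ be a flat torus of area $|T|$. We write $\langle u\rangle$ for the mean of a function on $T$, and $\Delta=4\partial\db$. Let $\Phi\colon T\to\Sph^n\subset\R^{n+1}$ be a non-constant harmonic map. We set
\[
 V:=|d\Phi|^2,\qquad L:=\Delta+V,\qquad \nu:=\frac1{4\pi}\int_TV,
\]
so that $L\Phi=0$. The index $k$ of $\Phi$ is the index of the Hermitian form
\[
 Q(f,f'):=-\int_T(Lf)\,\overline{f'},\qquad Q(f):=Q(f,f)=\int_T|df|^2-V|f|^2.
\]
We use the same notation when $f$ and $f'$ are functions on $\CC$ which transform under $\Gamma$ by one and the same unitary character.

Here is what we need to know about the conformal spectrum.

\begin{thm}\label{thm_known}
Let $c$ be the conformal class of $T$ and $k\geq2$.
\begin{enumerate}
 \item {\rm(\cite{CES})} $\Lambda_k(c)\geq\Lambda_{k-1}(c)+8\pi$.
 \item {\rm(\cite{NS,Pet}, see also \cite{KNPP2})} If this inequality is strict, there exists a harmonic map $\Phi\colon T\to\Sph^n$, of index at most $k$, such that $\int_T|d\Phi|^2=\Lambda_k(c)$.
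 \item {\rm(\cite{ESI})} Such a map also exists if a smooth metric attains $\Lambda_k(c)$.
 \item {\rm(\cite{EIR})} If $|\tau|^2\leq5/3$, the flat metric attains $\Lambda_1(c_\tau)=4\pi^2/\im\tau$.
\end{enumerate}
\end{thm}

In (2) and (3), the maximal metric is $|d\Phi|^2|dz|^2$ up to scaling, and its $k$th eigenvalue is $1$.

\subsection{Floquet solutions and the Fermi curve}\label{subsec_floquet}

Let
\[
 \Gamma^*:=\{\gamma\in\CC\mid\bar\gamma\omega+\gamma\bar\omega\in2\pi\Z\text{ for all }\omega\in\Gamma\},\qquad\hT:=\CC/\Gamma^*.
\]
The area of the dual torus $\hT$ is $|\hT|=\pi^2/|T|$. A pair $(s,\zeta)\in\CC^2$ defines the character $\omega\mapsto e^{i(\zeta\omega+s\bar\omega)}$ of $\Gamma$. This identifies the group of characters with
\[
 \mathcal C:=\CC^2/\{(\gamma,\bar\gamma)\mid\gamma\in\Gamma^*\}.
\]
The map $s\colon\mathcal C\to\hT$ is holomorphic, the function
\[
 \eta:=\zeta-\bar s
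\]
is well defined and pluriharmonic, and $(s,\eta)\colon\mathcal C\to\hT\times\CC$ is a diffeomorphism. The unitary characters are given by $\eta=0$. When $s$ is close to $0$ in $\hT$, we always take the representative $(s,\zeta)$ with $s$ close to $0$ in $\CC$.

A \emph{Floquet solution} is a solution of $L\psi=0$ on $\CC$ of the form $\psi=e^{i(\zeta z+s\bar z)}p$, where the \emph{periodic part} $p$ is a function on $T$. The equation for $p$ is
\begin{equation}\label{eq_periodic}
 L_{s,\zeta}\,p:=4(\partial+i\zeta)(\db+is)p+Vp=0.
\end{equation}

\begin{defin}
The Fermi curve $\mathcal F\subset\mathcal C$ is the set of characters of non-zero Floquet solutions.
\end{defin}

The operators $L_{s,\zeta}\colon H^2(T)\to L^2(T)$ form a holomorphic family of Fredholm operators of index zero, so $\mathcal F$ is locally the zero set of a holomorphic function. It contains the trivial character, and we will see after Lemma \ref{lem_infinity} that $\mathcal F\neq\mathcal C$. Hence it is an analytic curve.

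Let $Y$ be its normalization. It is a possibly disconnected Riemann surface, and the map $Y\to\mathcal C$ is proper, and injective outside of a discrete set. The adjoint of $L_{s,\zeta}$ is $L_{\bar\zeta,\bar s}$, and the conjugate of a Floquet solution has character $(-\bar\zeta,-\bar s)$. So the three involutions
\[
 \iota(s,\zeta)=(\bar\zeta,\bar s),\qquad\sigma(s,\zeta)=(-s,-\zeta),\qquad\sigma\iota
\]
act on $Y$. The fixed set $\mathcal R\subset Y$ of the antiholomorphic involution $\iota$ is a finite, possibly empty, union of disjoint analytic circles. The function $\eta$ vanishes on $\mathcal R$. Its other zeros lie above unitary singular points of $\mathcal F$, so there are finitely many of them. Near a point of $\mathcal R$, there is a coordinate $w$ in which $\iota(w)=\bar w$, and then
\begin{equation}\label{eq_reflection}
 \zeta(w)=\overline{s(\bar w)}.
\end{equation}

We will use twice the following standard fact. If holomorphic germs $e_1,\dots,e_a$ of one variable $w$, with values in a Hilbert space, are independent for $w\neq0$, then their span extends holomorphically, with the same dimension, to $w=0$. Indeed, one can divide by $w$ any relation that holds at $0$, and this lowers the order of vanishing of $e_1\wedge\dots\wedge e_a$. In particular, there is a holomorphic vector bundle $\mathcal K$ on $Y$ whose fibers consist of Floquet solutions, and contain all of them outside of a discrete set.

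\section{One half of the Fermi curve}\label{sec_fermi}

For a function $N$ on $\hT$, we denote by $\Var N$ its total variation, computed after scaling $\hT$ to unit area. This section is devoted to the following result.

\begin{thm}\label{thm_half}
There exists a connected component $X$ of $Y\smallsetminus\mathcal R$, invariant by $\sigma$, with the following properties.
\begin{enumerate}
 \item The closure of $X$ in $Y$ is the union of a compact set and of a punctured disk contained in $X$. Let $o$ be the puncture and $\hX:=X\cup\{o\}$. Then $s(o)=0$, $s$ is a local coordinate at $o$, and
 \[
  \lim_{o}\,s\zeta=\frac{\langle V\rangle}4=\frac{\pi\nu}{|T|}.
 \]
 \item For any square integrable holomorphic $1$-form $\phi$ on $\hX$,
 \[
  \frac i2\int_X\phi\wedge d\bar s=\pi\Res_o(\zeta\phi).
 \]
 \item Let $N(\xi)$ be the number of points of $\hX$ where $s=\xi$, counted with multiplicity. Then $N$ is an even function on $\hT$, its mean is $\nu$, and
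 \[
  \Var N\leq2\sqrt{\pi\nu}.
 \]
 \item Let $x_1,\dots,x_r$ be the points of $X$ where $s=0$. Let $a_i:=\ord_{x_i}s$ and $m_i:=\min(a_i,\ord_{x_i}\zeta)$. Then
 \[
  \sum_{i=1}^r(a_i-m_i)\leq k-1.
 \]
\end{enumerate}
\end{thm}

\subsection{Positive solutions}

For two functions on $\CC$, let $J(u,v):=*(u\,dv-v\,du)$, where $*dz=-i\,dz$ and $*d\bar z=i\,d\bar z$. This form is closed when $Lu=Lv=0$. Let $\psi$ be a Floquet solution with a non-trivial character. By Fourier series, there is a unique map $\Theta_\psi\colon\CC\to\CC^{n+1}$, with the same character, such that
\[
 d\Theta_\psi=J(\psi,\Phi).
\]
It depends continuously on $\psi$ and on its character. We set $H\psi:=\Phi\cdot\Theta_\psi$, where the dot is the bilinear product.

\begin{lem}\label{lem_H}
The function $H\psi$ is a Floquet solution with the same character as $\psi$. For any two Floquet solutions $u,v$ with non-trivial characters,
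\begin{equation}\label{eq_H}
 d(\Theta_u\cdot\Theta_v+uv)=J(u,Hv)-J(Hu,v).
\end{equation}
On the Floquet solutions with a given non-unitary character, $H$ has no real eigenvalue.
\end{lem}

\begin{proof}
As $|\Phi|=1$, we have $\Phi\cdot d\Theta_\psi=-*d\psi$, so
\begin{equation}\label{eq_dH}
 d(H\psi)=\Theta_\psi\cdot d\Phi-*d\psi.
\end{equation}
Moreover $\sum_jd\Theta_\psi^j\wedge*d\Phi^j=\sum_j(\psi\,d\Phi^j-\Phi^jd\psi)\wedge d\Phi^j=0$. Applying $d*$ to \eqref{eq_dH} therefore gives $\Delta H\psi=\Theta_\psi\cdot\Delta\Phi=-VH\psi$.

Equation \eqref{eq_dH} also gives $\Theta_v\cdot d\Theta_u=J(u,Hv)-u\,dv$. Exchanging $u$ and $v$ and adding, we get \eqref{eq_H}.

If $H\psi=h\psi$ with $h$ real and $\psi\neq0$, then \eqref{eq_H} with $u=\psi$ and $v=\bar\psi$ shows that $|\Theta_\psi|^2+|\psi|^2$ is a positive constant. So the character is unitary.
\end{proof}

We say that a Floquet solution with a non-unitary character is \emph{positive} if it belongs to the sum of the generalized eigenspaces of $H$ for the eigenvalues in the upper half-plane. \emph{Negative} solutions are defined with the lower half-plane. As $H$ is real, the conjugate of a negative solution is positive.

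\begin{lem}\label{lem_negative}
Fix $s\in\CC$. Let $\psi_j$ be finitely many positive solutions with characters $(s,\bar s+\eta_j)$. Then $Q\leq0$ on the span of the functions $e^{-i\eta_jz}\psi_j$, which all have the unitary character $(s,\bar s)$.
\end{lem}

\begin{proof}
To a solution $\psi$ with character $(s,\bar s+\eta)$, $\eta\neq0$, we associate
\[
 f=e^{-i\eta z}\psi,\qquad g=e^{-i\eta z}H\psi,\qquad U=e^{-i\eta z}(\Theta_\psi-i\psi\Phi).
\]
The equation $L\psi=0$ reads $Lf=-4i\eta\db f$, and the same holds for $g$. Let $\psi'$ be a second solution, with the same $s$. We have
\[
 (\Theta_\psi-i\psi\Phi)\cdot\overline{(\Theta_{\psi'}-i\psi'\Phi)}=\Theta_\psi\cdot\overline{\Theta_{\psi'}}+\psi\overline{\psi'}+i\left(H\psi\,\overline{\psi'}-\psi\,\overline{H\psi'}\right).
\]
By \eqref{eq_H}, the $\db$-derivative of this function is $-2i\bigl(\overline{H\psi'}\,\db\psi-\overline{\psi'}\,\db H\psi\bigr)$. In other words,
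\[
 (\db-i\overline{\eta'})\bigl(U\cdot\overline{U'}\bigr)=-2i\left(\overline{g'}\,\db f-\overline{f'}\,\db g\right).
\]
Integrating over $T$, we obtain
\begin{equation}\label{eq_lyapunov}
 Q(f,g')-Q(g,f')=4i\eta\int_T\left(\overline{g'}\,\db f-\overline{f'}\,\db g\right)=2i\int_T(\eta U)\cdot\overline{(\eta'U')}.
\end{equation}

Now let $f_t:=\sum_jc_je^{-i\eta_jz}e^{itH}\psi_j$, with $c_j\in\CC$, and let $U_j(t)$ be associated with $e^{itH}\psi_j$. By \eqref{eq_lyapunov},
\[
 \frac d{dt}Q(f_t)=2\int_T\Bigl|\sum_jc_j\eta_jU_j(t)\Bigr|^2\geq0.
\]
The $\psi_j$ are positive, so $f_t\to0$, in a finite dimensional space, when $t\to+\infty$. Hence $Q(f_0)\leq0$.
\end{proof}

\begin{lem}\label{lem_infinity}
Along any sequence of non-zero positive solutions such that $|\eta|\to\infty$, we have $s\to0$ in $\hT$ and $4s\zeta\to\langle V\rangle$.
\end{lem}

\begin{proof}
It is enough to prove it for a subsequence, so we can choose representatives such that $s\to s_0\in\CC$. Normalize the periodic parts by $\lVert p\rVert_{L^2}=1$. By Lemma \ref{lem_negative}, they are bounded in $H^1$, so we can assume that $p\to p_0\neq0$ in $L^2$. Equation \eqref{eq_periodic} shows that $\zeta(\db+is)p$ is bounded in $H^{-1}$. Therefore $(\db+is_0)p_0=0$, which forces $s_0\in\Gamma^*$.

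Changing representatives, we have $s_0=0$, and $p_0$ is a non-zero constant. The mean of \eqref{eq_periodic} is $4s\zeta\langle p\rangle=\langle Vp\rangle$, and the result follows.
\end{proof}

By conjugation, $\bar\zeta\to0$ in $\hT$ along any sequence of non-zero negative solutions such that $|\eta|\to\infty$. So a character with $|\eta|$ large, and with both $s$ and $\bar\zeta$ away from $\Gamma^*$, is not in $\mathcal F$. This proves that $\mathcal F\neq\mathcal C$.

\subsection{Proof of Theorem \ref{thm_half}}

For $s\neq0$ small, Equation \eqref{eq_periodic} is equivalent to $Z_sp=\zeta p$, where
\begin{equation}\label{eq_Z}
 Z_sp:=i\partial p+\frac i4(\db+is)^{-1}(Vp)=\frac{\langle Vp\rangle}{4s}+Z'_sp.
\end{equation}
Here $Z'_s\colon H^1\to L^2$ is bounded and holomorphic in $s$, including at $s=0$.

\subsubsection{Construction of $X$}
On a component of $Y\smallsetminus\mathcal R$ with the zeros of $\eta$ removed, $H$ is a continuous endomorphism of $\mathcal K$ without real eigenvalues. So the positive and negative parts of $\mathcal K$ have constant rank there. Let $X$ be the union of the components on which the positive part is not zero. It is not empty, since $\sigma\iota$ exchanges the two parts.

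The function $\eta$ is unbounded on each component of $X$. Otherwise that component would be relatively compact, and $\eta$, being harmonic and zero on the boundary, would be constant. This would give $d\zeta=d\bar s$, hence $d\zeta=ds=0$, which is absurd.

By Lemma \ref{lem_infinity}, if $R$ is large, then on $X_R:=X\cap\{|\eta|>R\}$ the function $s$ is small, non-zero, and comparable to $1/\zeta$. In particular it is not constant on any component of $X$.

\begin{claim}
For $R$ large enough, $s$ is injective on $X_R$.
\end{claim}

\begin{proof}
If not, as $s$ is an open map, we find arbitrarily small values of $s$ with two positive solutions such that $\zeta_1\neq\zeta_2$ are both comparable to $1/s$. Their periodic parts span a plane which is invariant by $Z_s$. By Lemma \ref{lem_negative}, the $H^1$ and $L^2$ norms are uniformly equivalent on this plane. So, by \eqref{eq_Z}, the restriction of $Z_s$ is the sum of a uniformly bounded map and of a map of rank at most one and of norm $O(1/|s|)$. Its determinant $\zeta_1\zeta_2$ is then $O(1/|s|)$, a contradiction.
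\end{proof}

Above a small punctured disk around $0$, the map $s\colon X_R\to\CC$ is proper and injective, hence biholomorphic. So $X$ has exactly one end on which $\eta$ is unbounded. It follows that $X$ is connected, and we have (1).

On the end of $\sigma(X)$, the function $\zeta$ takes all large values. So $\bar\zeta$ does not tend to $0$ in $\hT$, and the negative part of $\mathcal K$ is zero on $\sigma(X)$. Hence $\sigma(X)=X$, and $N$ is even. As $\sigma\iota(X)$ carries negative solutions, $\iota(X)\neq X$. Thus the closure of $X$ is a surface with smooth compact boundary $\partial X\subset\mathcal R$.

\subsubsection{Area and length}
We have $d(\eta\phi)=\phi\wedge d\bar s$. As $\eta$ is smooth up to $\partial X$ and vanishes there, it is, near $\partial X$, a limit in $H^1$ of functions which vanish on a neighborhood of $\partial X$. So the only boundary term in Stokes' formula comes from $o$, and $\int_X\phi\wedge d\bar s=-2\pi i\Res_o(\zeta\phi)$. This is (2).

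Taking $\phi=ds$, we see that the area of $X$ for the metric $|ds|^2$ is
\[
 \mathcal A=\frac{\pi^2\nu}{|T|}=\nu|\hT|.
\]
So the mean of $N$ is $\nu$.

Let $\ell$ be the length of $\partial X$ for the same metric. For any smooth $1$-form $\beta$ on $\hT$, we have $\int_{\hT}N\,d\beta=\int_{\partial X}s^*\beta$. So (3) follows from the next claim.

\begin{claim}
We have $\ell\leq2\sqrt{\pi\mathcal A}$.
\end{claim}

\begin{proof}
Let $\alpha>0$, and let $\chi$ be a function on $[0,\infty)$ with $\chi'(r)=\sqrt{1+\alpha^2r^2}-\alpha r$. Set $a=\chi''$ and $b=\chi'/r$. The function $r\chi'$ has positive derivative and tends to $1/(2\alpha)$, so $a+b>0$. Differentiating $\chi'^2+2\alpha r\chi'=1$ gives $ab=-\alpha(a+b)$.

At a point of $X$ where $\eta=re^{i\theta}\neq0$, we compute in a holomorphic coordinate
\begin{align*}
 \Delta\bigl(\chi(|\eta|)\bigr)&=a\,|e^{-i\theta}\zeta'-e^{i\theta}s'|^2+b\,|e^{-i\theta}\zeta'+e^{i\theta}s'|^2\\
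 &\geq\frac{4ab}{a+b}|s'|^2=-4\alpha|s'|^2.
\end{align*}
We integrate over $X$ and apply Green's formula. The isolated zeros of $\eta$ do not contribute, because the gradient is bounded near them. The flux at $o$ is $2\pi\lim r\chi'=\pi/\alpha$. By \eqref{eq_reflection}, the inward normal derivative of $|\eta|$ along $\partial X$ is $2|s'|$. Hence
\[
 -4\alpha\mathcal A\leq\frac\pi\alpha-2\ell,
\]
and we conclude by optimizing in $\alpha$.
\end{proof}

\subsubsection{The index}
Let $a:=\sum a_i$. Near each $x_i$, choose a coordinate $w$ such that $s=w^{a_i}$, and a holomorphic section of $\mathcal K$ without zeros. For $s\neq0$ small, we get $a$ points of $X$ above $s$. At these points $\eta\neq0$, the values of $\zeta$ are distinct, and the chosen solutions are positive. Their periodic parts are eigenvectors of $Z_s$, so they span an $a$-dimensional space $W_s$, invariant by $Z_s$.

Writing each periodic part as $\sum_{j<a_i}w^jp_{i,j}(s)$, we see that the holomorphic functions $p_{i,j}(s)$ span $W_s$. So $W_s$ extends holomorphically to an $a$-dimensional space $W_0\subset H^2(T)$. By Lemma \ref{lem_negative} and continuity, $Q\leq0$ on $W_0$.

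Let $Z(s)$ be the matrix of $Z_s$ in a holomorphic frame of $W_s$. By \eqref{eq_Z}, it has at most a simple pole at $0$, and its residue sends $p\in W_0$ to the constant function $\langle Vp\rangle/4$. If this residue were not zero, $W_0$ would contain the constants and the trace of the residue would be $\langle V\rangle/4\neq0$. But the eigenvalues of $Z(s)$ are bounded. Therefore $Z(s)$ is holomorphic and
\[
 \langle Vp\rangle=0\quad\text{for all }p\in W_0.
\]
It follows that the constant $1$ is not in $W_0$ and is $Q$-orthogonal to it. Hence $Q\leq0$ on the space $W:=W_0\oplus\CC$, of dimension $a+1$.

An element of $W$ which is orthogonal to the negative eigenfunctions of $-L$ has to be in $\ker L$. So $k\geq a+1-\dim(W\cap\ker L)$. If $p+c\in W\cap\ker L$, then $\langle V(p+c)\rangle=0$, so $c=0$. Letting $s\to0$ in \eqref{eq_Z}, we get $4\db Z(0)p=iLp=0$. Thus $Z(0)p$ is a constant which belongs to $W_0$, that is, $Z(0)p=0$. We have shown that
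\[
 k\geq a+1-\dim\ker Z(0).
\]
Finally, $\dim\ker Z(0)$ is at most the multiplicity at $(0,0)$ of the function
\[
 (s,\zeta)\longmapsto\det(\zeta-Z(s))=\prod_i\prod_{w^{a_i}=s}\bigl(\zeta-\zeta(w)\bigr),
\]
and this multiplicity is $\sum m_i$. This proves (4), and ends the proof of Theorem \ref{thm_half}.

\begin{rem}
If $V$ is constant, $\hX$ is the disk $4|s|^2<V$, with $\zeta=V/(4s)$, and $N(\xi)$ counts the points of $\xi+\Gamma^*$ in this disk. So Theorem \ref{thmintro_energy} can be read as a nonlinear analogue of Minkowski's theorem on lattice points.
\end{rem}

\section{Control of the number of sheets}\label{sec_sheets}

\subsection{Eisenstein series}

For $j\geq0$, consider the distribution on $\hT$
\[
 G_j(s):=\sum_{\omega\in\Gamma\smallsetminus0}\omega^{-j}e^{i(\bar s\omega+s\bar\omega)}.
\]
For $j\geq4$, it is a $C^1$ function. We will work with the two even functions
\[
 A(s):=G_4(0)-G_4(s),\qquad B(s):=G_6(0)-G_6(s).
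\]

\begin{lem}\label{lem_extension}
There exist meromorphic functions $\bA$ and $\bB$ on $\mathcal C$, holomorphic where $s\neq0$, which coincide with $A(s)$ and $B(s)$ on the non-trivial unitary characters. The functions $s\bA$ and $s\bB$ are holomorphic near $\{s=0\}$ and vanish to order at least $3$ at $(0,0)$. On $X$, near $o$,
\begin{equation}\label{eq_asymptotics}
 \bA=\frac{\zeta^4}{4!}\left(1-\frac4\nu+O(s)\right),\qquad\bB=-\frac{\zeta^6}{6!}\left(1-\frac6\nu+O(s)\right).
\end{equation}
\end{lem}

\begin{proof}
We have $\partial_{\bar s}G_j=iG_{j-1}$ and $G_0=|\hT|\delta_0-1$. So, on $\CC\smallsetminus\Gamma^*$, $G_j$ is in a unique way a polynomial in $\bar s$ with holomorphic coefficients. Replacing $\bar s$ by $\zeta$ gives a holomorphic function $\mathbf G_j$, which descends to $\mathcal C\smallsetminus\{s=0\}$ by uniqueness. As $\partial_{\bar s}(1/s)=\pi\delta_0$, an induction shows that, near $s=0$ and for $j\geq1$,
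\[
 \mathbf G_j=\frac{i|\hT|}{\pi s}\,\frac{(i\zeta)^{j-1}}{(j-1)!}-\frac{(i\zeta)^j}{j!}+\sum_{l<j}\varphi_{j,l}(s)\zeta^l,
\]
with $\varphi_{j,l}$ holomorphic. For $j=4,6$, the sum of the last two terms is an even function of $(s,\zeta)$, with value $G_j(0)$ at the origin. This gives the order of vanishing. Equation \eqref{eq_asymptotics} follows from $\lim_os\zeta=\nu|\hT|/\pi$.
\end{proof}

For $t\in\CC$, let $f_t:=A-tB$ and $\mathbf f_t:=\bA-t\bB$. We write the cubic term of $s\mathbf f_t$ at the origin as $s^3P_t(\zeta/s)$, where $P_t$ is a polynomial of degree at most $3$. Then
\begin{equation}\label{eq_cone}
 f_t(s)=s^2P_t(\bar s/s)+O(|s|^3).
\end{equation}
If $P_t$ has no zero on the unit circle, the local degree of $f_t$ at $0$ is $2$ minus the number of zeros of $P_t$ in the unit disk.

\begin{defin}
A point $\xi\in\hT$ is \emph{good} if $2\xi\neq0$, $B(\xi)\neq0$ and, for $t=A(\xi)/B(\xi)$,
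\begin{itemize}
 \item the polynomial $P_t$ has no zero in the closed unit disk;
 \item the only zeros of $f_t$ in $\hT\smallsetminus0$ are $\xi$ and $-\xi$, and they are non-degenerate.
\end{itemize}
\end{defin}

The local degrees of the zeros of $f_t$ add up to zero, and $f_t$ is even. So, if $\xi$ is good, $f_t$ has local degree $-1$ at $\xi$ and at $-\xi$.

\begin{rem}\label{rem_open}
To be good is an open condition on the pair $(\Gamma,\xi)$. Indeed, $A$ and $B$ depend continuously on $\Gamma$ in the $C^1$ topology. Near $0$, once the explicit singular term is removed, they solve the elliptic equation $\partial_{\bar s}^7u=0$. So $P_t$ varies continuously, and the remainder in \eqref{eq_cone} is locally uniform. Therefore no zero appears near $0$ under a small perturbation, and there remain exactly two non-degenerate zeros elsewhere.
\end{rem}

\subsection{The sheets above a good point}

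\begin{prop}\label{prop_sheets}
For all good points $\xi\notin s(\partial X)$, with at most two exceptions,
\[
 2N(\xi)\leq3k+5.
\]
If $\nu>6$, there is no exception, and equality implies that $\bA/\bB$ does not take the value $A(\xi)/B(\xi)$ on $X$.
\end{prop}

\begin{proof}
By \eqref{eq_asymptotics}, $\bA$ and $\bB$ do not both vanish identically on $X$. So there is at most one $t$ such that $\mathbf f_t$ vanishes identically on $X$, and there is none if $\nu>6$. We leave aside the corresponding good points, and set $t=A(\xi)/B(\xi)$.

We apply the argument principle on $\hX$ to the function $\mathbf f_t/(f_t\circ s)$. It is equal to $1$ on $\partial X$, except at the finitely many points of $\partial X$ where $s=0$. At such a point, $\zeta/s$ tends to a number $u$ of modulus $1$, by \eqref{eq_reflection}, and
\[
 \frac{\mathbf f_t}{f_t\circ s}=\frac{P_t(u)}{P_t(\bar s/s)}\,\bigl(1+O(|w|)\bigr).
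\]
As $P_t$ has a logarithm on the closed unit disk, the argument of this function has zero total change along a small half-circle around the point. So the boundary does not contribute. Hence the sum of the orders of $\mathbf f_t$ on $\hX$ is equal to the sum of the local degrees of the zeros of $f_t\circ s$.

The second sum is $2\left(1+\sum a_i\right)-2N(\xi)$. As for the first one, Lemma \ref{lem_extension} shows that the order of $\mathbf f_t$ is at least $-6$ at $o$, at least $3m_i-a_i$ at $x_i$, and non-negative elsewhere. Therefore, by Theorem \ref{thm_half} (4),
\[
 2N(\xi)\leq8+3\sum_i(a_i-m_i)\leq3k+5.
\]
In case of equality, the order of $\mathbf f_t$ is everywhere equal to the lower bound that we used. The same lower bounds hold for $\bB$, so $\bB/\mathbf f_t$ has no pole. This means that $\bA/\bB\neq t$.
\end{proof}

The next result says that equality cannot occur too often. It uses the inequality conjectured by Suita, proved by B\l ocki \cite{Blo} for plane domains and by Guan and Zhou \cite{GZ} in general.

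\begin{thm}[\cite{Blo,GZ}]\label{thm_suita}
Let $S$ be an open Riemann surface admitting a Green function, and $w$ a local coordinate centered at $o\in S$. Write the negative Green function with pole at $o$ as $\log|w|+\log c+O(|w|)$. Then
\[
 c^2\leq\pi\sup\left|\frac{\phi}{dw}(o)\right|^2,
\]
where $\phi$ runs over the holomorphic $1$-forms such that $\frac i2\int_S\phi\wedge\bar\phi\leq1$.
\end{thm}

\begin{prop}\label{prop_omitted}
Suppose that $\nu>6$, and that $\bB/\bA$ takes on $X$ no value in a compact set $K\subset\CC$. Then the projection of $K$ on the real axis has measure at most
\[
 \frac{2\pi\nu}{15|T|}\cdot\frac{\nu-6}{\nu-4}.
\]
\end{prop}

\begin{proof}
This measure is at most $4\capa K$, where $\capa$ is the logarithmic capacity \cite[Section 5.3]{Ran}. So we can assume that $\capa K>0$. We take $w=1/\zeta$ as a coordinate at $o$. By \eqref{eq_asymptotics},
\[
 \frac{\bB}{\bA}\sim-\frac{b}{w^2},\qquad\text{where }b:=\frac1{30}\cdot\frac{\nu-6}{\nu-4}.
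\]
So $\bB/\bA$ maps $\hX$ into the component of $\infty$ in the complement of $K$. Let $g_K$ be the positive Green function of that component, with pole at $\infty$. The function $-\frac12g_K\circ(\bB/\bA)$ is negative and subharmonic on $\hX$. Near $o$, it differs from $\log|w|+\frac12\log(\capa K/b)$ by a term which tends to $0$. Hence $\hX$ has a Green function, which is at least as large as this function, and $\capa K\leq bc^2$.

On the other hand, Theorem \ref{thm_half} (2) and the Cauchy--Schwarz inequality give $\pi|(\phi/dw)(o)|\leq\sqrt{\mathcal A}$ for the forms $\phi$ of Theorem \ref{thm_suita}. So $c^2\leq\mathcal A/\pi=\pi\nu/|T|$, and the result follows.
\end{proof}

\section{Control of the energy near the equilateral torus}\label{sec_equilateral}

In this section, $\Gamma=\Z+e^{i\pi/3}\Z$ unless it carries an index. We use the coordinates
\[
 s=x+\frac{iy}{\sqrt3},\qquad\omega=\frac{p+iq\sqrt3}2,
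\]
where $p$ and $q$ are integers of the same parity. Then $\bar s\omega+s\bar\omega=px+qy$, and $\Gamma^*$ is generated by $(x,y)=(\pi,\pi)$ and $(\pi,-\pi)$.

We call \emph{mirrors} the six closed geodesics of $\hT$ through $0$ whose angle with the real axis is a multiple of $\pi/6$. They cut $\hT$ into twelve isometric triangles with angles $\pi/2$, $\pi/3$ and $\pi/6$.

\begin{lem}\label{lem_mirrors}
Every point $\xi$ of a mirror such that $2\xi\neq0$ is good. Moreover, on the segment $\{y=0,\ 0<x<\pi\}$, the function $B/A$ is real and injective, with a single pole, and
\[
 \left|\frac{d(B/A)}{d\cos x}\right|\geq3.8\qquad\text{when }-0.9\leq\cos x\leq0.
\]
\end{lem}

We postpone the proof of this lemma and first explain how it implies Theorem \ref{thmintro_energy}.

\subsection{Proof of Theorem \ref{thmintro_energy}}

Suppose that the theorem is false. Then there exist lattices $\Gamma_j=\Z+\tau_j\Z$, with $\tau_j\to e^{i\pi/3}$, and harmonic maps on $\CC/\Gamma_j$ such that
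\[
 k_j\geq2,\qquad\nu_j\geq2k_j+\frac{13}8.
\]
We identify the dual tori with $\hT$ by linear maps which tend to the identity, and we consider the functions $N_j$ given by Theorem \ref{thm_half}. Let $\mathcal G\subset\hT$ be the open set of good points for $\Gamma$. By Remark \ref{rem_open} and Proposition \ref{prop_sheets}, on any compact subset of $\mathcal G$ we have $2N_j\leq3k_j+5$ almost everywhere, for $j$ large.

The sequence $\nu_j$ is bounded. Otherwise, along a subsequence, $N_j/\nu_j$ has mean $1$ and its total variation tends to $0$, so it tends to $1$ in $L^1$. This contradicts $\limsup(3k_j+5)/(2\nu_j)\leq3/4$.

By the compactness theorem for functions of bounded variation, we can therefore assume that $k_j=k$, that $\nu_j\to\nu\geq2k+13/8$, and that $N_j\to N$ in $L^1$ and almost everywhere. The function $N$ is even and integer valued, its mean is $\nu$, and
\[
 \Var N\leq2\sqrt{\pi\nu},\qquad N\leq N_0:=\left\lfloor\frac{3k+5}2\right\rfloor\quad\text{almost everywhere on }\mathcal G.
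\]

We now scale $\hT$ to unit area. The Cheeger constant of a triangle of perimeter $P$ and area $S$ is $(P+\sqrt{4\pi S})/(2S)$, see \cite{KL}. For our twelve triangles, $S=1/12$ and $P=3^{-1/4}(1+\sqrt3)/\sqrt2$, so this constant is
\[
 h=14.947\dots
\]
Write $N-N_0=N_+-N_-$, with $N_\pm$ the positive and negative parts, so that $\Var N=\Var N_++\Var N_-$. By Lemma \ref{lem_mirrors}, $N_+$ has zero trace on the sides of the triangles. Hence $\Var N_+\geq h\int N_+$, and we obtain
\begin{equation}\label{eq_main}
 h(\nu-N_0)+\left(\Var N_-+h\int_{\hT}N_-\right)\leq2\sqrt{\pi\nu}.
\end{equation}
The function $h\nu-2\sqrt{\pi\nu}$ is increasing for $\nu\geq1$. So, to reach a contradiction, it is enough to test \eqref{eq_main} at $\nu=2k+13/8$.

If $k=2$, then $N_0=5$, and $5h/8>9.3$ while $2\sqrt{45\pi/8}<8.5$.

If $k\geq4$, then $h(\nu-N_0)\geq h(k/2-7/8)>2\sqrt{\pi(2k+13/8)}$. Indeed, for $k=4$ the two sides are $16.8\dots$ and $10.9\dots$, and the first one grows faster.

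There remains the case $k=3$, where $N_0=7$. Equation \eqref{eq_main} then gives $7.625\leq\nu<7.66$, and we need the term in parentheses.

\begin{claim}
If $k=3$, then $\Var N_-+h\int N_-\geq0.53$.
\end{claim}

\begin{proof}
As $\nu<7.66$ and $|T|=\sqrt3/2$, the bound of Proposition \ref{prop_omitted} is less than $1.69$ for $j$ large.

Let $I$ be the set of $x\in(0,\pi)$ such that $-0.9\leq\cos x\leq0$, with a small open interval around the pole of $B/A$ removed. For $|y|$ small and $j$ large, the points of $I\times\{y\}$ are good for $\Gamma_j$. Moreover $x\mapsto\re(B_j/A_j)(x,y)$ is $C^1$-close to $(B/A)(x,0)$ on $I$, so it is injective. For almost every such $y$, Propositions \ref{prop_sheets} and \ref{prop_omitted}, applied to compact subsets of the domain of integration, give
\[
 \int_{\{x\in I\,\mid\,N_j(x,y)=7\}}\left|\partial_x\re\frac{B_j}{A_j}\right|dx\leq1.69.
\]
We let $j\to\infty$, then we let $y$ tend to $0$ from above or from below, and finally we shrink the interval around the pole. Let $N^\uparrow$ and $N^\downarrow$ be the two traces of $N$ on the mirror $\{y=0\}$. They are integers, at most $7$. By Lemma \ref{lem_mirrors}, each of them is equal to $7$ on a set of values of $\cos x\in[-0.9,0]$ of measure at most $1.69/3.8<0.45$.

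So each trace of $N_-$ is at least $1$ on a set of $x\in(0,\pi)$ of measure at least $0.45$. As $N$ is even, the same holds in $(-\pi,0)$. On the torus of unit area, the length element of this mirror is $dx/|\hT|^{1/2}\geq0.296\,dx$. Hence the integrals of the two traces of $N_-$ add up to at least $4\times0.45\times0.296>0.53$.

The mirror has length less than $2$, so its tubular neighborhood of radius $1/h$ is embedded. On each normal segment of length $1/h$, the trace of $N_-$ is at most its variation plus its mean. Integrating along the mirror, on both sides, proves the claim.
\end{proof}

For $k=3$, Equation \eqref{eq_main} now gives
\[
 9.86<\frac{5h}8+0.53\leq2\sqrt{\frac{61\pi}8}<9.79.
\]
This contradiction proves Theorem \ref{thmintro_energy}.

\subsection{Proof of Lemma \ref{lem_mirrors}}

The symmetries of $\Gamma$ give
\begin{equation}\label{eq_rotation}
 A(e^{i\pi/3}s)=e^{2i\pi/3}A(s),\qquad B(e^{i\pi/3}s)=B(s),
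\end{equation}
and show that $A$ and $B$ are conjugated when $x$ or $y$ changes sign. So the set of good points is invariant by rotation, and we only have to consider the mirrors $\{x=0\}$ and $\{y=0\}$, on which $A$ and $B$ are real. Their union is the set $\{\sin x\sin y=0\}$. They meet at $0$ and at the point $(\pi,0)=(0,\pi)$, which has order two.

We sum the Eisenstein series along the rows of $\Gamma$ with Lipschitz's formula: for $\im\tau>0$, $u\in\R$ and $j\geq2$,
\begin{equation}\label{eq_lipschitz}
 \sum_{m\in\Z}\frac{e^{-2\pi imu}}{(m+\tau)^j}=\frac{(-2\pi i)^j}{(j-1)!}\sum_{r\in u+\Z,\ r>0}r^{j-1}e^{2\pi ir\tau}.
\end{equation}
We set $\kappa:=\pi\sqrt3$. The first claim confines the zeros of $f_t$, for real $t$, to the two mirrors.

\begin{claim}\label{claim_imaginary}
If $t\in[-0.6,0.6]$, then $|\im f_t|\geq0.1\,|\sin x\sin y|$.
\end{claim}

\begin{proof}
Using the symmetries above and $(x,y)\mapsto(\pi-x,\pi-y)$, we can assume that $0<y<\pi$ and $x=\pi u$ with $0<u\leq1/2$.

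We start with $\im B=\sum\im(\omega^{-6})\sin px\sin qy$. The number $\omega^6$ is real when $|\omega|^2\in\{1,3,4\}$, and the next value of $|\omega|^2$ is $7$. The mean of $|pq|=\frac2{\sqrt3}|\im\omega^2|$ over the six rotations of $\omega$ is at most $\frac4{3\sqrt3}|\omega|^2$. Finally, $\sum_{\omega\neq0}|\omega|^{-4}=\pi^2L(2,\chi_{-3})=7.7111\dots$ Therefore
\[
 |\im B|\leq\frac4{3\sqrt3}\left(7.712-6-\frac69-\frac6{16}\right)\sin x\sin y\leq0.52\sin x\sin y.
\]

For $A$, we apply \eqref{eq_lipschitz} with $\tau=qe^{i\pi/3}$, $q\geq1$, and sum the geometric series in $q$. This gives $\im A=\frac{4\pi^4}3\,\Sigma\,\sin y$, where
\[
 \Sigma=g_0(u)+\sum_{l\geq1}(-1)^{l+1}\bigl(g_l(l-u)-g_l(l+u)\bigr),\qquad g_l(r):=\frac{r^3}{\cosh\kappa r-(-1)^l\cos y}.
\]
The term $g_0(u)$ is positive. For $l=1$, we have
\[
 \log\frac{g_1(1-u)}{g_1(1+u)}\geq\log\frac{\cosh\kappa(1+u)+1}{\cosh\kappa(1-u)+1}-3\log\frac{1+u}{1-u}\geq4u,
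\]
because the middle term is concave in $u$, vanishes at $0$, and equals $2.018\dots$ at $1/2$. We also have
\[
 \sqrt{g_1(1-u)g_1(1+u)}\geq\frac{(1-u^2)^{3/2}}{\cosh\kappa+\cosh\kappa u}\geq0.005275.
\]
As $a-b\geq\sqrt{ab}\,\log(a/b)$ when $a\geq b>0$, the term $l=1$ is at least $0.0211\,u$.

For $l\geq2$, $g_l$ is decreasing on $[3/2,\infty)$, and
\[
 0\leq g_l(l-u)-g_l(l+u)\leq\frac{2l^3\sinh\kappa l\,\sinh\kappa u}{(\cosh\kappa l-\cosh\kappa u)^2}\leq61\,l^3e^{-\kappa l}\,u,
\]
where we used $\sinh\kappa u\leq2u\sinh(\kappa/2)$. These terms add up to less than $0.0094\,u$. Hence $\Sigma\geq0.0117\,u$, and $\im A\geq0.48\sin x\sin y$. The claim follows since $0.48-0.6\times0.52>0.1$.
\end{proof}

We now study $A/B$ along the two mirrors. For $c=\cos\theta$, let $K_m(c):=(1-\cos m\theta)/(1-\cos\theta)$. We have $K_1=1$ and $K_2=2(1+c)$. The identity $K_m=m+2\sum_{0<j<m}(m-j)\cos j\theta$ shows that, on $[-1,1]$,
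\[
 0\leq K_m\leq m^2,\qquad|K_m'|\leq\frac{m^2(m^2-1)}6.
\]
For $-1<\rho<0$, define
\[
 F(c):=\sum_{m,r\geq1}r^3\rho^{mr}K_m(c),\qquad D(c):=\sum_{m,r\geq1}(r^5-r^3)\rho^{mr}K_m(c).
\]
We apply \eqref{eq_lipschitz}, with $u=0$, to the horizontal rows of $\Gamma$ when $x=0$, and to its vertical rows when $y=0$. In both cases $B$ is a non-zero constant times $(1-c)(F+D)$, and
\begin{align}
 \frac AB&=-\frac5{\pi^2}\,\frac F{F+D}&&\text{on }\{x=0\},\text{ with }c=\cos y,\ \rho=-e^{-\pi\sqrt3},\label{eq_first_mirror}\\
 \frac AB&=\frac{15}{\pi^2}\,\frac F{F+D}&&\text{on }\{y=0\},\text{ with }c=\cos x,\ \rho=-e^{-\pi/\sqrt3}.\label{eq_second_mirror}
\end{align}

\begin{claim}\label{claim_monotone}
In both cases, for $c\in[-1,1]$, we have $F+D\neq0$, $F'D-FD'>0$ and $|A/B|<0.6$. In the second case, $F$ has a single zero, which lies in $(-0.9,0)$, and on $[-0.9,0]$ we have $|F|\leq0.0293$ and $F'D-FD'\geq0.005$.
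\end{claim}

\begin{proof}
Summing separately the terms with $r=1$, we get
\[
 F=-\frac w{v+c}+\sum_{m\geq1}\alpha_mK_m,\qquad D=\sum_{m\geq1}\delta_mK_m,
\]
where $w=\frac{1+\rho}{2(1-\rho)}$, $v=-\frac{1+\rho^2}{2\rho}$ and, with $z=\rho^m$,
\[
 \alpha_m=\frac{z(1+4z+z^2)}{(1-z)^4}-z,\qquad\delta_m=\frac{24z^2(1+3z+z^2)}{(1-z)^6}.
\]
When $-0.0044\leq z\leq0.0008$, we have
\begin{equation}\label{eq_tails}
 7.8\,z^2\leq\alpha_m\leq8.1\,z^2,\qquad23\,z^2\leq\delta_m\leq24.3\,z^2.
\end{equation}

In the first case, $\rho=-0.004333\dots$, $w=0.4956\dots$, $v=115.38\dots$, and \eqref{eq_tails} holds for all $m$. So $F\leq-0.00409$ and $0<D\leq0.00046$. In the derivatives of the two series, the term $m=2$ is positive and larger than the sum of the absolute values of the following ones. Hence $F'>0$ and $D'>0$, and $F'D-FD'>0$. Finally $1<F/(F+D)<1.13$, so $|A/B|<0.6$.

In the second case, $\rho=-0.16303\dots$ and, with errors less than $10^{-5}$,
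\begin{align*}
 w&=0.35982,&\alpha_1&=0.12967,&\delta_1&=0.13854,\\
 v&=3.14836,&\alpha_2&=0.00619,&\delta_2&=0.02153.
\end{align*}
Equation \eqref{eq_tails} holds for $m\geq3$, and gives
\[
 0\leq\sum_{m\geq3}\alpha_mK_m\leq0.00145,\qquad\sum_{m\geq3}\alpha_m|K_m'|\leq0.00201,\qquad\sum_{m\geq3}\delta_m|K_m'|\leq0.00601.
\]
Therefore, on $[-1,1]$,
\[
 F'\geq\frac w{(v+c)^2}+0.01035\geq0.0312,\qquad D\geq0.1385,\qquad0<D'\leq0.0491.
\]
The increasing function $F$ satisfies
\[
 F(-1)\geq-0.0379,\qquad-0.0293\leq F(-0.9)<0<F(0)\leq0.0293,\qquad F(1)\leq0.0693.
\]
It follows that $F+D\geq0.1$ and $|F/(F+D)|\leq0.38$, so $|A/B|<0.6$. It also follows that
\[
 F'D-FD'\geq0.0312\times0.1385-0.0693\times0.0491>0.
\]
On $[-0.9,0]$, we have $F'\geq0.0466$, so
\[
 F'D-FD'\geq0.0466\times0.1385-0.0293\times0.0491\geq0.005.\qedhere
\]
\end{proof}

We can now finish the proof of the lemma. Consider the path which goes from $0$ to $(0,\pi)=(\pi,0)$ along $\{x=0\}$, and comes back to $0$ along $\{y=0\}$. Together with its opposite, it covers the two mirrors. The derivative of $F/(F+D)$ is $(F'D-FD')/(F+D)^2$. So, by \eqref{eq_first_mirror}, \eqref{eq_second_mirror} and Claim \ref{claim_monotone}, $A/B$ is strictly increasing along this path, and its derivative is not zero inside either segment. Its values fill an open interval $(t_-,t_+)\subset[-0.6,0.6]$, which contains $0$.

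Let $\xi$ be a point of the two mirrors with $2\xi\neq0$, and $t=A(\xi)/B(\xi)$. By Claim \ref{claim_imaginary} and the monotonicity, the only zeros of $f_t$ in $\hT\smallsetminus0$ are $\pm\xi$. At these points, the derivative of $f_t$ along the mirror is real and non-zero. By Claim \ref{claim_imaginary}, the normal derivative has a non-zero imaginary part. So these zeros are non-degenerate.

For any $t\in(t_-,t_+)$, the limit of $|f_t(s)|/|s|^2$ along a ray issued from $0$ is positive. This follows from Claim \ref{claim_imaginary} if the ray is not on a coordinate axis, and from $t\neq t_\pm$ if it is. By \eqref{eq_cone}, $P_t$ has no zero on the unit circle, so its number of zeros in the unit disk does not depend on $t\in(t_-,t_+)$.

We compute this number at $t=0$. By \eqref{eq_rotation}, $P_0(u)$ is a polynomial in $u^3$, so it has $0$ or $3$ zeros in the disk, and the local degree of $f_0$ at $0$ is $2$ or $-1$. The other zeros of $f_0$ are two opposite points, which have the same local degree. As the local degrees add up to zero, the one at $0$ is even. So $P_t$ has no zero in the closed unit disk, and $\xi$ is good.

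Finally, on $\{y=0\}$ and for $-0.9\leq c\leq0$, Equation \eqref{eq_second_mirror} and Claim \ref{claim_monotone} give
\[
 \left|\frac{d(B/A)}{dc}\right|=\frac{\pi^2}{15}\,\frac{F'D-FD'}{F^2}\geq\frac{\pi^2}{15}\cdot\frac{0.005}{0.0293^2}\geq3.8.
\]
This ends the proof of Lemma \ref{lem_mirrors}.

\section{Applications}\label{sec_applications}

\subsection{The conformal spectrum}

\begin{proof}[Proof of Theorem \ref{thmintro_spectrum}]
We have $8\pi^2/\sqrt3=14.51\ldots\times\pi$. So we can shrink the neighborhood of Theorem \ref{thmintro_energy} in such a way that $|\tau|^2\leq5/3$ and $4\pi^2/\im\tau>29\pi/2$ whenever $c_\tau\in\mathcal U$. Let $c=c_\tau\in\mathcal U$. By Theorem \ref{thm_known} (1) and (4),
\begin{equation}\label{eq_lower}
 \Lambda_k(c)\geq\frac{4\pi^2}{\im\tau}+8\pi(k-1)>8\pi k+\frac{13\pi}2,
\end{equation}
and the first inequality is an equality for $k=1$.

Let $k\geq2$. Suppose that $\Lambda_k(c)>\Lambda_{k-1}(c)+8\pi$, or that a smooth metric attains $\Lambda_k(c)$. By Theorem \ref{thm_known}, there is a harmonic map $\Phi$ of index $k'\leq k$ such that $\int_T|d\Phi|^2=\Lambda_k(c)$. The $k'$th eigenvalue of the metric $|d\Phi|^2|dz|^2$ is $1$. This metric may have conical singularities, but allowing them does not change the conformal spectrum \cite{KNPP2}. So $\Lambda_{k'}(c)\geq\Lambda_k(c)$, and Theorem \ref{thm_known} (1) forces $k'=k$. Theorem \ref{thmintro_energy} then contradicts \eqref{eq_lower}.

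Hence, for every $k\geq2$, $\Lambda_k(c)=\Lambda_{k-1}(c)+8\pi$ and no smooth metric attains this value. The theorem follows by induction.
\end{proof}

\subsection{Finsler tori}

\begin{proof}[Proof of Theorem \ref{thmintro_finsler}]
Let $F'=e^\varphi F$. In dimension $2$, the Holmes--Thompson volume is multiplied by $e^{2\varphi}$ and the symbol of the Finsler--Laplacian by $e^{-2\varphi}$, see \cite[Section 4.4]{BC}. Set $g':=e^{2\varphi}a_F\,g_F$. This metric is in $c_\tau$, and its volume form is that of $F'$. By the conformal invariance of the Dirichlet integrand, the Rayleigh quotient of $F'$ is
\[
 \frac{\int a_F\,|du|^2_{g'}\,dv_{g'}}{\int u^2\,dv_{g'}}.
\]
The min-max principle gives
\[
 (\min a_F)\,\lambda_k(g')\leq\lambda_k(F')\leq(\max a_F)\,\lambda_k(g').
\]
When $\varphi$ varies, $g'$ runs over the whole conformal class $c_\tau$. Both assertions now follow from Theorem \ref{thmintro_spectrum}.
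\end{proof}

\end{document}
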